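\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black, citecolor=black}

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}

\title{Singularities of Fano fibrations in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shokurov's conjecture on the discriminant of Fano type fibrations in mixed characteristic, in every dimension, at all sufficiently large primes.
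\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\bf Introduction}

All schemes are noetherian and excellent and have a dualising complex. The goal of this paper is to bound the singularities of the fibres of Fano type fibrations over arithmetic bases.

Let $f\colon X\to Z$ be a contraction and let $(X,B)$ be a pair with $K_X+B\sim_\R 0/Z$. For a prime divisor $P$ over $Z$, let $t_P$ be the lc threshold of the fibre over the generic point of $P$ (see \ref{ss-pairs}). The numbers $1-t_P$ are the coefficients of the discriminant b-divisor. Strengthening a conjecture of M$^{\rm c}$Kernan, Shokurov conjectured that if $(X,B)$ is $\epsilon$-lc and $-K_X$ is big over $Z$, then $t_P$ is bounded away from zero in terms of $\epsilon$ and the dimension; see \cite{B16}. In particular, the multiplicities of the fibres should be bounded.

Over fields of characteristic zero, special cases were treated in \cite{MP,AB,B16,BC,HJL}, and the conjecture was proved by Birkar \cite{B23}. His proof uses the minimal model program and complements \cite{B19} to obtain a bounded boundary. It then uses the toroidal and toric models of \cite{B25}, which are built from towers of curve fibrations, to arrive at a question about lattice points. In large positive characteristic, X.~Jiang \cite{J} treated relative dimension one. We know of no earlier result for arbitrary relative dimension in positive or mixed characteristic. In that generality resolution of singularities, the minimal model program and boundedness of complements are all unavailable.
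\bigskip

{\textbf{\sffamily{Fano type fibrations.}}}
Our main result proves the conjecture in mixed characteristic away from finitely many primes. The excluded primes depend only on $\epsilon$ and the relative dimension. There is no restriction on the dimension of the base, on its ramification over $\Z$, or on its residue fields.

\begin{thm}\label{t-main}
Let $d\in\N$ and $\epsilon\in(0,1]$. Then there exist $p_0\in\N$ and $\delta>0$, depending only on $d,\epsilon$, with the following property. Assume that
\begin{itemize}
\item $(X,B)$ is an $\epsilon$-lc pair,
\item $f\colon X\to Z$ is a contraction of relative dimension $d$,
\item the function field of $Z$ has characteristic zero,
\item $K_X+B\sim_\R 0/Z$, and $-K_X$ is big over $Z$.
\end{itemize}
Then $t_P\ge\delta$ for every prime divisor $P$ over $Z$ whose residue characteristic is zero or greater than $p_0$. In particular, if $p_0!$ is invertible on $Z$, then all coefficients of the discriminant b-divisor are at most $1-\delta$.
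\end{thm}

\begin{cor}\label{c-mult}
Let $d\in\N$ and $\epsilon\in(0,1]$. Then there exist $p_0,l\in\N$, depending only on $d,\epsilon$, with the following property. Let $R$ be an excellent discrete valuation ring of mixed characteristic $(0,p)$ with $p>p_0$. Let $X\to\Spec R$ be a contraction of relative dimension $d$ such that $X$ is $\epsilon$-lc and $-K_X$ is ample. Then every component of the special fibre has multiplicity at most $l$.
\end{cor}
\bigskip

{\textbf{\sffamily{Fibrations with bounded generic fibre.}}}
Characteristic zero enters Theorem \ref{t-main} only through boundedness of Fano varieties \cite{B21}, applied to the generic fibre. If that fibre is already known to be bounded, we also cover equal positive characteristic, and we find the exact order of the bound.

\begin{thm}\label{t-bounded}
Let $d,r\in\N$. Then there exist $p_0\in\N$ and $c>0$, depending only on $d,r$, with the following property. Assume that
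\begin{itemize}
\item $R$ is an excellent discrete valuation ring whose residue characteristic is zero or greater than $p_0$, and $P\in\Spec R$ is the closed point,
\item $X\to\Spec R$ is a contraction whose generic fibre has dimension $d$ and has degree at most $r$ in some projective embedding,
\item $(X,B)$ is $\epsilon$-lc for some $\epsilon\in(0,1]$, and $K_X+B\sim_\R0$.
\end{itemize}
Then $t_P\ge c\,\epsilon^{d+1}$.
\end{thm}

The exponent $d+1$ cannot be lowered; see \ref{ss-example}.
\bigskip

{\textbf{\sffamily{Valuations of bounded complexity.}}}
These results come from a statement about valuations on a polynomial ring. Let $K$ be a complete discretely valued field, and let $v,w$ be divisorial valuations on $K(x_1,\dots,x_d)$ extending the valuation of $K$. We write $A(v)$ for the weight of $dx_1\wedge\dots\wedge dx_d$ at $v$, which is a normalised log discrepancy, and we put
$$
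\dist(v,w)=\sup_f\frac{|v(f)-w(f)|}{\deg f},
$$
where $f$ runs over the non-constant polynomials. We say that $w$ has complexity at most $N$ if it is monomial in some $d$ polynomials of degree at most $N$. Precise definitions are in Section 2.

\begin{thm}\label{t-approx}
Let $d,b\in\N$. Then there exist $p_0,N\in\N$, depending only on $d,b$, with the following property. Assume that the residue characteristic of $K$ is zero or greater than $p_0$. Then for every divisorial valuation $v$ on $K(x_1,\dots,x_d)$ and every $\sigma>0$, there is a divisorial valuation $w$ of complexity at most $N$ such that
$$
A(w)+b\dist(v,w)\le A(v)+\sigma.
$$
\end{thm}

Theorem \ref{t-approx} takes the place of complements. It shows that $t_P$ is nearly computed by a toric valuation on a model to which $X$ maps with bounded degree. Diophantine approximation on that model then finishes the proof. This last reduction is of the kind used in \cite{B23,B25}, and as in \cite{B25} we keep control of degrees along a tower of curve fibrations.

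We prove Theorem \ref{t-approx} one variable at a time, using resultants and Newton polygons. In residue characteristic zero this is all that is needed. In residue characteristic $p$ the valuations involved can be wildly ramified, however large $p$ is. To avoid them we show that $v$ is almost determined by its values on polynomials of degree less than $p$. We prove two such estimates. One holds for all $v$, but with an error that depends on the coordinates. The other has no such error, but holds only in bounded complexity. We alternate between them.

We do not settle the conjecture at the primes $p\le p_0$. Our results concern the discriminant b-divisor, and we make no claim about positivity of the moduli b-divisor.

\section{\bf Preliminaries}

\subsection{Pairs and discriminants}\label{ss-pairs}
A \emph{contraction} is a projective morphism $f\colon X\to Z$ of normal integral schemes with $f_*\mathcal O_X=\mathcal O_Z$. For pairs we follow \cite{K}; boundaries are effective $\R$-divisors. A pair $(X,B)$ is \emph{$\epsilon$-lc} if the log discrepancy $a(E,X,B)$ is at least $\epsilon$ for every prime divisor $E$ on every normal birational model of $X$. This definition does not require resolutions.

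Assume $K_X+B\sim_\R0/Z$, and let $P$ be a prime divisor over $Z$. We put
$$
t_P=\inf_E\frac{a(E,X,B)}{m_E},
$$
where $E$ runs over the prime divisors over $X$ such that $\ord_E$ restricts to $m_E\ord_P$ with $m_E>0$.

\subsection{Divisorial valuations and weights}\label{ss-weights}
Let $R$ be an excellent discrete valuation ring with fraction field $K$ and uniformiser $\pi$. We denote its residue characteristic by $p$, \emph{with the convention that $p=\infty$ in residue characteristic zero}. Until the end of Section 6 we assume that $R$ is complete, although the definitions in this subsection do not need it.

Valuations extend that of $K$, normalised by $v(\pi)=1$. Let $L/K$ be a finitely generated field extension. A valuation $v$ on $L$ is \emph{divisorial} if it is proportional to $\ord_E$, where $E$ is a component of the special fibre of a normal model of $L$ over $R$. Equivalently, its residue extension has the same transcendence degree as $L/K$. This property is preserved by restriction to subfields containing $K$ and by finite extensions. We write $\frac1{m(v)}\Z$ for the value group.

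The valuation ring $\mathcal O$ of $v$ is regular, so the relative dualising module $\omega_{\mathcal O/R}$ is free of rank one. It spans the line $\omega_{L/K}$ of canonical forms. If $\omega\in\omega_{L/K}$ is $h\neq 0$ times a generator of $\omega_{\mathcal O/R}$, its \emph{weight} at $v$ is
$$
A_\omega(v)=v(h)+\frac1{m(v)}-1.
$$
Up to an additive constant, this is the weight function of \cite{MN}.

For a finite extension $L'/L$, duality gives $\omega_{L'/K}=\Hom_L(L',L)\otimes\omega_{L/K}$. For $h\in L'$ we write $\underline v(h)=\min\tilde v(h)$, where $\tilde v$ runs over the extensions of $v$ to $L'$.

\begin{lem}\label{l-duality}
Let $L'/L$ be finite and let $v$ be divisorial on $L$.
\begin{enumerate}
\item If $[L':L]<p$, then $A_\omega(\tilde v)=A_\omega(v)$ for every extension $\tilde v$, where $\omega$ also denotes its pullback to $L'$.
\item For every non-zero $\phi\in\Hom_L(L',L)$,
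$$
\inf_{h\ne0}\big(v(\phi(h))-\underline v(h)\big)=\min_{\tilde v}A_{\phi\otimes\omega}(\tilde v)-A_\omega(v).
$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $e$ be the ramification index of $\tilde v$. In (1) the extension is tame, so the different has exponent $e-1$, and the claim follows.

For (2), the integral closure $\mathcal O'$ of $\mathcal O$ is finite over $\mathcal O$, and $\omega_{\mathcal O'/R}=\Hom(\mathcal O',\omega_{\mathcal O/R})$. After completion we can treat each $\tilde v$ separately. Multiplying $\phi$ by an element of $L'$ changes both sides by the same amount, so we can assume that $\phi$ generates $\Hom(\mathcal O',\mathcal O)$. Then $\phi(\mathfrak m'^{\,i})=\mathfrak m^{\lfloor i/e\rfloor}$ for all $i\in\Z$, and both sides equal $1/m(\tilde v)-1/m(v)$.
\end{proof}

\subsection{Discs}\label{ss-discs}
Let $v'$ be divisorial on $L$, and fix an extension of it to $\overline L$. For $z\in\overline L$ and $r\in\Q$, define a valuation on $\overline L(y)$ by
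$$
v'_{z,r}\Big(\sum a_i(y-z)^i\Big)=\min_i\,\big(v'(a_i)+ir\big).
$$
It depends only on the \emph{disc} $\{\alpha\in\overline L: v'(\alpha-z)\ge r\}$. We call $r$ the \emph{depth} of the disc. The divisorial extensions of $v'$ to $L(y)$ are exactly the restrictions of the $v'_{z,r}$. When we speak of the disc of such an extension, we have fixed a presentation.

Roots are always counted with multiplicity. If $n_f(s)$ is the number of roots of $f\in L[y]$ in the disc of centre $z$ and depth $s$, then for $\rho\le r$,
\begin{equation}\label{e-roots}
v'_{z,r}(f)-v'_{z,\rho}(f)=\int_\rho^r n_f(s)\,ds.
\end{equation}

\begin{lem}\label{l-disc}
Let $v$ be the restriction of $v'_{z,r}$ to $L(y)$. Then
$$
A_{\omega\wedge dy}(v)\ge A_\omega(v')+r.
$$
Equality holds if the disc contains an element of degree less than $p$ over $L$.
\end{lem}
\begin{proof}
If $z\in L$, then $v$ is monomial with respect to $y-z$ and a uniformiser of $v'$. So it is an lc place of the corresponding simple normal crossings pair on $\PP^1_{\mathcal O}$, and this gives equality. If $[L(z):L]<p$, equality follows from that case and Lemma \ref{l-duality}(1).

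In general, take a finite normal extension $L'/L$ containing $z$, and a non-zero $\phi\in\Hom_L(L',L)$. Extend $\phi$ linearly to $L'(y)\to L(y)$. The extensions of $v$ to $L'(y)$ are conjugate. Hence each is given by a disc of depth $r$ with centre in $L'$, and their restrictions to $L'$ are all the extensions $\tilde v'$ of $v'$. The infimum in Lemma \ref{l-duality}(2) taken over $L'(y)$ is at most the one taken over $L'$. Therefore
$$
\min_{\tilde v'}A_{\phi\otimes\omega}(\tilde v')+r-A_{\omega\wedge dy}(v)\le\min_{\tilde v'}A_{\phi\otimes\omega}(\tilde v')-A_\omega(v'),
$$
which is the required inequality.
\end{proof}

\subsection{Distance and complexity}\label{ss-distance}
Put $K_j=K(x_1,\dots,x_j)$. The degree of a polynomial is its total degree, and $V_n$ is the space of polynomials in $x_1,\dots,x_j$ of degree at most $n$. Let $v$ be divisorial on $K_j$, and let $v_i$ be its restriction to $K_i$. We write $A(v)$ for the weight of $dx_1\wedge\dots\wedge dx_j$, and
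$$
A^\times(v)=A(v)-\sum v(x_i)
$$
for the weight of $d\log x_1\wedge\dots\wedge d\log x_j$. The depth of the disc of $v_i$ over $v_{i-1}$ is at least $v(x_i)$. So Lemma \ref{l-disc} gives
\begin{equation}\label{e-monotone}
0\le A^\times(v_1)\le\dots\le A^\times(v_j),
\end{equation}
and it gives $A^\times(v)=0$ when $v$ is monomial in the $x_i$.

For divisorial $v,u$ on $K_j$, let $\theta(v,u)$ be the least $\theta\ge0$ such that
$$
v(f)-u(f)\le\theta\deg f
$$
for all non-zero polynomials $f$. Define $\tau(v,u)$ in the same way, using only the polynomials of degree less than $p$. Then
$$
\dist(v,u)=\max\{\theta(v,u),\theta(u,v)\}
$$
is a metric. By (\ref{e-roots}), changing the depth of a disc by $\ell$ moves the valuation a distance at most $|\ell|$. Moving to the disc of centre $0$ and depth $0$, and using induction on $j$, we see that all distances are finite.

Polynomials $P_1,\dots,P_j$ form a \emph{monomial system} for $v$ if
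$$
v\Big(\sum c_aP^a\Big)=\min_a v(c_aP^a)\qquad\text{for all }c_a\in K.
$$
They are then algebraically independent. We say that $v$ has \emph{complexity at most $N$} if it has a monomial system of degree at most $N$. In this case $[K_j:K(P)]\le N^j$ by B\'ezout's theorem.

\subsection{Newton polygons}\label{ss-newton}
We often adjoin auxiliary variables $T$ with prescribed weights. Every valuation under consideration is then extended monomially in $T$, with these same weights. Degrees do not count the variables $T$.

Let $\chi(X)$ be a polynomial with $\chi(0)\neq0$, whose coefficients lie in $K[x_1,\dots,x_j,T]$ and have degree at most $e$. Its Newton polygons with respect to $v$ and $u$ differ by at most $e\dist(v,u)$. Hence, for each $M$, the sum of the $M$ smallest values of its roots changes by at most $2e\dist(v,u)$ when $v$ is replaced by $u$. The same holds for the sum of the $M$ largest values.

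\section{\bf Lifting valuations}

In this section we move a valuation on a subfield and show that a given extension of it can follow at a comparable distance. The results hold for every $p$.

\subsection{Covers of bounded degree}
Let $P_1,\dots,P_j\in K[x_1,\dots,x_j]$ be algebraically independent and of degree at most $N$. Distances between valuations on $K(P)$ are measured in the variables $P$ and denoted by $\dist_P$.

\begin{lem}\label{l-relation}
Let $F,G\in K[x,T]$ be non-zero and of degree at most $e$. Then the minimal polynomial of $F/G$ over $K(P,T)$ can be scaled to have coefficients in $K[P,T]$ of degree at most $(2N)^je$ in $P$.
\end{lem}
\begin{proof}
Put $l=(2N)^j$ and $m=le$. The polynomials $P^aF^iG^{l-i}$ with $|a|\le m$ and $0\le i\le l$ have degree at most $2Nm$. Their number is
$$
(l+1)\binom{m+j}j>\binom{2Nm+j}j,
$$
so they are linearly dependent over $K(T)$. By Gauss's lemma, the primitive minimal polynomial divides the resulting relation.
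\end{proof}

\begin{lem}\label{l-cover}
There is $C=C(j,N)$ with the following property. Let $v$ be divisorial on $K_j$, with restriction $\bar v$ to $K(P)$. Then every divisorial valuation $\bar u$ on $K(P)$ has an extension $u$ to $K_j$ such that
$$
\dist(v,u)\le C\dist_P(\bar v,\bar u).
$$
\end{lem}
\begin{proof}
Put $\eta=\dist_P(\bar v,\bar u)$ and $C=4N^j(2N)^j$. Let $u_1,\dots,u_k$ be the extensions of $\bar u$, so that $k\le N^j$. Suppose that for each $i$ there is a polynomial $f_i$ with $|u_i(f_i)-v(f_i)|>C\eta\deg f_i$. Taking powers, we can assume that all the $f_i$ have the same degree $e$.

Give $T_i$ the weight $v(f_i)$ and put
$$
h=\prod_{i=1}^k\frac{f_iT_i}{(f_i+T_i)^2}.
$$
Then $u(h)=\sum_i|u(f_i)-v(f_i)|$ for every $u$. So the least value of $h$ at an extension of $\bar v$ is zero. By Lemma \ref{l-relation} and \ref{ss-newton}, the least value of $h$ at an extension of $\bar u$ is at most $4k(2N)^je\eta\le Ce\eta$. This contradicts the choice of the $f_i$.
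\end{proof}

\subsection{Discs containing many roots}
We now write $L=K_{j-1}$, $x'=(x_1,\dots,x_{j-1})$ and $y=x_j$. The roots of $g\in K[x',y]$ are its roots in $\overline L$ as a polynomial in $y$, but $\deg g$ is still the total degree.

\begin{lem}\label{l-lift}
For each $b\ge1$ there is $C=C(b)$ with the following property. Let $v$ be divisorial on $K_j$, with restriction $v'$ to $L$. Assume that its disc has depth $r$ and contains at least $(\deg g)/b$ roots of a non-constant polynomial $g$. Then every divisorial valuation $w'$ on $L$ has a divisorial extension $w$ to $K_j$ such that
\begin{itemize}
\item the disc of $w$ has depth at most $r$,
\item this disc contains at least $(\deg g)/(2b)$ roots of $g$, and
\item $\dist(v,w)\le C\dist(v',w')$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Step 1.}
Put $D=\deg g$ and $\eta=\dist(v',w')$. We can assume $\eta>0$. Let $M\ge D/b$ be the number of roots of $g$ in the disc of $v$. Put $C_0=4b(4b+1)$, and choose a rational number $s$ with
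$$
2bC_0\eta\le s\le3bC_0\eta.
$$
Fix an extension of $w'$ to $\overline L$. Consider the discs over $w'$ of depth $r-s$ which contain at least $M/2$ roots of $g$. They are disjoint, so their number $k$ is at most $2b$. Let $w_1,\dots,w_k$ be the corresponding valuations.

It is enough to show that $\dist(v,w_i)\le s+C_0\eta$ for some $i$. Suppose not. Then there are polynomials $f_1,\dots,f_k$ with
\begin{equation}\label{e-bad}
|w_i(f_i)-v(f_i)|>(s+C_0\eta)\deg f_i.
\end{equation}
Taking powers, we can assume that they all have the same degree $e$, a positive multiple of $D$. We allow $k=0$.

\emph{Step 2.}
For a root $\alpha$ of $g$ and for $u\in\{v',w'\}$, put
$$
\Pi_u(\alpha)=\frac1D\max\{0,\ Ms-u_{\alpha,r}(g)+u_{\alpha,r-s}(g)\}+\frac1e\sum_{i=1}^k|u_{\alpha,r}(f_i)-v(f_i)|.
$$
This is non-negative. By (\ref{e-roots}), $\Pi_{v'}$ vanishes at the $M$ roots in the disc of $v$.

We express $\Pi_u$ as the value of a rational function. Give variables $T$, $T'$, $T_0$ the weights $r$, $r-s$, $eMs/D$, and give $T_i$ the weight $v(f_i)$ for $1\le i\le k$. Put
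$$
G_1=g(x',y+T)^{e/D},\qquad G_2=T_0\,g(x',y+T')^{e/D},\qquad F_i=f_i(x',y+T),
$$
and
$$
F=G_2\prod_{i=1}^kF_iT_i,\qquad G=(G_1+G_2)\prod_{i=1}^k(F_i+T_i)^2.
$$
Then $F$ and $G$ have degree at most $e'=(2k+1)e$, they do not vanish at $y=\alpha$, and
$$
u\big(F(\alpha)/G(\alpha)\big)=e\,\Pi_u(\alpha).
$$

\emph{Step 3.}
The roots of the polynomial $\Res_y(g,GX-F)$ in $X$ are the elements $F(\alpha)/G(\alpha)$. By the Sylvester determinant, its coefficients have degree at most $2De'$ in $x'$. With respect to $v'$, the sum of the $M$ smallest values of its roots is zero. By \ref{ss-newton}, the corresponding sum for $w'$ is at most $4De'\eta$. So some root $\alpha$ of $g$ satisfies
$$
\Pi_{w'}(\alpha)\le\frac{4De'\eta}{Me}\le C_0\eta.
$$

Since $DC_0\eta\le Ms/2$, the first term of $\Pi_{w'}(\alpha)$ shows that
$$
w'_{\alpha,r}(g)-w'_{\alpha,r-s}(g)\ge Ms/2.
$$
By (\ref{e-roots}), the disc of centre $\alpha$ and depth $r-s$ contains at least $M/2$ roots of $g$. Thus $w'_{\alpha,r-s}$ is one of the $w_i$. For this $i$,
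$$
|w_i(f_i)-v(f_i)|\le se+|w'_{\alpha,r}(f_i)-v(f_i)|\le(s+C_0\eta)e,
$$
which contradicts (\ref{e-bad}).
\end{proof}

\section{\bf Bounds on complexity}

In this section we produce monomial systems by counting leading terms, as in the theory of Newton--Okounkov bodies \cite{LM}.

\subsection{Leading exponents}\label{ss-exponents}
Let $P_1,\dots,P_j$ be a monomial system of degree at most $N$ for a divisorial valuation $v$ on $K_j$. For $f=\sum c_aP^a\neq0$, let $\mu(f)\in\Z^j$ be the lexicographically least $a$ with $v(c_aP^a)=v(f)$. Then $\nu=(v,\mu)$ defines a valuation on $K(P)$, with the lexicographic order on its values. Given an extension of $v$ to $\overline{K_j}$, we extend $\nu$ to a valuation
$$
\nu=(v,\mu)\colon\overline{K_j}^{\,*}\to\Q\times\Q^j
$$
with that first component. This is possible because all extensions of $v|_{K(P)}$ are conjugate.

Let $\gr$ denote associated graded objects for $\nu$. Non-zero homogeneous elements of the graded ring of a field are invertible, so graded modules over it are free. For a finite field extension, the rank of the graded extension is at most the degree. We use three facts.

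(1) If $V\subset\overline{K_j}$ is a finite-dimensional $K$-vector space, then $\gr V$ has rank $\dim V$ over $\gr K$. Indeed, $V$ has an orthogonal basis for $v$ because $K$ is complete and discretely valued, and one then applies Gaussian elimination with respect to $\mu$.

(2) Every non-zero $f\in V_n$ satisfies $\|\mu(f)\|_\infty\le(2N)^jn$. Indeed, Lemma \ref{l-relation} gives a relation $\sum a_i(P)f^i=0$ with $\deg a_i\le(2N)^jn$, and two of its non-zero terms must have the same value.

(3) Let $L'\supset K(P)$ be a subfield of $\overline{K_j}$ such that $\gr L'$ has rank at most $e$ over $\gr K(P)=(\gr K)[P^{\pm1}]$. Let $V\subset L'$ be a finite-dimensional $K$-vector space with $\|\mu\|_\infty\le H$ on $V\setminus\{0\}$. Then $\dim V\le e(2H+1)^j$. This follows from (1) by choosing a homogeneous basis of $\gr L'$.

\begin{lem}\label{l-restrict}
If $v$ has complexity at most $N$ on $K_j$, then the complexity of each restriction $v_i$ is bounded in terms of $j,N$.
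\end{lem}
\begin{proof}
Consider the polynomials in $x_1,\dots,x_i$ of degree at most $n$. Their exponents $\mu$ lie in a group containing $\Z^j$ with index at most $N^j$. Each exponent accounts for rank at most $N^j$ over $\gr K$. If the exponents span a space of dimension less than $i$, then (1) and (2) give $\binom{n+i}i\le Cn^{i-1}$ with $C=C(j,N)$. So for some bounded $n$ there are $i$ such polynomials with linearly independent exponents. Distinct monomials in them have distinct exponents, hence they form a monomial system for $v_i$.
\end{proof}

\begin{lem}\label{l-complexity}
Let $w$ be divisorial on $K_j$, and assume that its restriction $w'$ to $L=K_{j-1}$ has complexity at most $N$. Assume that the disc of $w$ contains at least $(\deg g)/b$ roots of a polynomial $g$ with $1\le\deg g<p$. Then the complexity of $w$ is bounded in terms of $j,N,b$.
\end{lem}
\begin{proof}
\emph{Step 1.}
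We first find a centre of bounded degree. Let $L^h\subset\overline L$ be the henselisation at $w'$, and let $\alpha$ be a root of $g$ in the disc. Since $\deg g<p$, this root is separable over $L^h$. The Galois conjugates of the disc over $L^h$ are disjoint and contain equally many roots of $g$, so there are at most $b$ of them. Let $z$ be the mean of those conjugates of $\alpha$ which lie in the disc. Their number is less than $p$, so $z$ lies in the disc. It is fixed by the stabiliser of the disc, so $[L^h(z):L^h]\le b$.

Take $\nu=(w',\mu)$ on $\overline L$ as in \ref{ss-exponents}, for a monomial system $P_1,\dots,P_{j-1}$ of $w'$. Since $\gr L^h=\gr L$, the rank of $\gr L^h(z)$ over $\gr K(P)$ is at most $bN^{j-1}$.

\emph{Step 2.}
Suppose that no non-zero $f\in V_n$ has a root in the disc. Then $f\mapsto f(z)$ is injective on $V_n$. Moreover, for every $\beta$ in the disc we have $w'(f(\beta)-f(z))>w'(f(z))$, hence $\nu(f(\beta))=\nu(f(z))$.

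Put $D=\deg g$. The coefficients of $\Res_y(g,X-f)$ are polynomials in $x'$ of degree at most $2Dn$. At least $D/b$ of its roots have value $\nu(f(z))$. So its Newton polygon for $\nu$ has an edge of some length $l\ge D/b$ corresponding to this value, and $l\,\nu(f(z))$ is the difference of the values of two coefficients. By \ref{ss-exponents}(2),
$$
\|\mu(f(z))\|_\infty\le4b(2N)^{j-1}n.
$$
Now \ref{ss-exponents}(3) gives
$$
\binom{n+j}j\le bN^{j-1}\big(8b(2N)^{j-1}n+1\big)^{j-1},
$$
which fails for some $n$ depending only on $j,N,b$.

\emph{Step 3.}
Thus some polynomial $P_j$ of bounded degree has a root in the disc. Its initial form for $w$ is a non-constant polynomial in the initial form of $y-z$. Hence $w(\sum c_iP_j^i)=\min w(c_iP_j^i)$ for all $c_i\in L$, and $P_1,\dots,P_j$ is a monomial system for $w$.
\end{proof}

\section{\bf Polynomials of degree less than $p$}

\subsection{Controlled valuations}
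Let $\kappa,\sigma\ge0$. We say that a divisorial valuation $v$ on $K_d$ is \emph{$(\kappa,\sigma)$-controlled} if
$$
\theta(v_j,u)\le\tau(v_j,u)+\kappa\dist(v_j,u)+\sigma
$$
for every $1\le j\le d$ and every divisorial valuation $u$ on $K_j$. When $p=\infty$, every valuation is $(0,0)$-controlled. In this section we give two sufficient conditions for finite $p$.

\subsection{Valuations of bounded complexity}
The first is a uniform version of Fujita approximation; compare \cite[\S3]{LM}. We use a theorem of Khovanskii \cite{Kh}. If a finite set $\Gamma\ni0$ generates a lattice $\Lambda\subset\R^j$ and has convex hull $\Delta$, then the set of sums of $k$ elements of $\Gamma$ has
$$
(1+o(1))\,k^j\vol(\Delta)/\vol(\R^j/\Lambda)
$$
elements as $k\to\infty$.

\begin{prop}\label{p-fujita}
Let $d,N\in\N$ and $\kappa>0$. If $p$ is sufficiently large in terms of $d,N,\kappa$, then every divisorial valuation on $K_d$ of complexity at most $N$ is $(\kappa,0)$-controlled.
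\end{prop}
\begin{proof}
By Lemma \ref{l-restrict}, after increasing $N$ it is enough to prove
$$
\theta(v,u)\le\tau(v,u)+\kappa\dist(v,u)
$$
for $v$ of complexity at most $N$ on $K_j$. We use the notation of \ref{ss-exponents}. Fix $n$ with $N\le n<p$. The constants $C$ below depend only on $j,N$.

\emph{Step 1.}
Let $\Gamma=\mu(V_n\setminus\{0\})$, let $\Delta$ be its convex hull, and let $\Lambda\supset\Z^j$ be the lattice it generates. Let $\mathcal G\subset\gr K_j$ be the ring generated by the non-zero homogeneous elements of $\gr V_n$ and their inverses. The parts of $\mathcal G$ with a given exponent in $\Lambda$ all have the same rank $e_0$ over $\gr K$. The number $e=e_0[\Lambda:\Z^j]$ is the rank of $\mathcal G$ over $\gr K(P)$, so $e\le N^j$.

By \ref{ss-exponents}(2), $\Delta$ lies in a cube of side $Cn$. So it contains at most $\vol(\Delta)+Cn^{j-1}$ points of each coset of $\Z^j$. Therefore
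\begin{equation}\label{e-volume}
\frac{n^j}{j!}\le\dim V_n\le e_0\,\#\Gamma\le e\vol(\Delta)+Cn^{j-1}.
\end{equation}

\emph{Step 2.}
Let $U_k\subset\mathcal G$ be the span of the products of $k$ elements of $\gr V_n$. Bringing a basis of the exponent zero part of $\mathcal G$ to a common denominator, we find $k_0$ such that $U_{k_0}$ contains $e_0$ independent elements with the same exponent. Multiply these by products of $k-k_0$ homogeneous elements. By Khovanskii's theorem, $U_k$ has rank at least $(1+o(1))\,e\vol(\Delta)k^j$.

Choose products of $k$ elements of $V_n$ whose initial forms are a basis of $U_k$, and let $Y_k\subset V_{kn}$ be their span. By (\ref{e-volume}), there is $C_1=C_1(j,N)$ such that
\begin{equation}\label{e-codim}
\liminf_{k\to\infty}\frac{\dim Y_k}{\dim V_{kn}}\ge1-\frac{C_1}n.
\end{equation}
Since $n<p$, each chosen product satisfies
\begin{equation}\label{e-Yk}
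v(f)-u(f)\le kn\,\tau(v,u).
\end{equation}
These products are orthogonal for $v$, so (\ref{e-Yk}) holds for all non-zero $f\in Y_k$.

\emph{Step 3.}
We can assume $\kappa<1$. Put $\lambda=\kappa/2$, and take $n\ge N$ with $\lambda^j>C_1/n$. This choice depends only on $j,N,\kappa$, and we require $p>n$.

Let $g$ be a non-constant polynomial and put $t=(v(g)-u(g))/\deg g$. Put $m=\lfloor\lambda kn\rfloor$ and $l=\lfloor(1-\lambda)kn/\deg g\rfloor$. By (\ref{e-codim}), the subspaces $g^lV_m$ and $Y_k$ of $V_{kn}$ have a non-zero common element when $k$ is large. So (\ref{e-Yk}) gives
$$
lt\deg g-m\dist(v,u)\le kn\,\tau(v,u).
$$
Letting $k\to\infty$ we get $(1-\lambda)t\le\tau(v,u)+\lambda\dist(v,u)$. As $t\le\dist(v,u)$, it follows that $t\le\tau(v,u)+\kappa\dist(v,u)$.
\end{proof}

\subsection{Arbitrary valuations}\label{ss-perfectoid}
The second estimate is an analogue of the uniform approximation of valuation ideals in \cite{ELS}. In characteristic $p$ we decompose a $p$-power root of a polynomial in a monomial basis, as in the construction of test ideals in \cite{BMS}. In mixed characteristic we use perfectoid roots instead, an idea that goes back in this context to \cite{MS}.

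Assume $p<\infty$, and let $\mathbf C$ be the completed algebraic closure of $K$. Put
$$
S=\mathbf C\langle X_0^{1/p^\infty},\dots,X_j^{1/p^\infty}\rangle.
$$
Let $S^\flat$ be its tilt, $g\mapsto g^\sharp$ the multiplicative map $S^\flat\to S$, and $\varpi\in\mathbf C$ a pseudo-uniformiser dividing $p$. Scholze's approximation lemma \cite[Lemma 6.5]{S} says the following. Let $f\in S^\circ$ be homogeneous, let $c\ge0$ be rational and let $\varepsilon>0$. Then there is $g\in S^{\flat\circ}$, homogeneous of the same degree, such that
$$
|f-g^\sharp|\le|\varpi|^{1-\varepsilon}\max\{|f|,|\varpi|^c\}
$$
at every point of $\operatorname{Spa}(S,S^\circ)$.

\begin{prop}\label{p-demailly}
Every divisorial valuation $v$ on $K_d$ is $\big(\frac d{p-1},\frac{A^\times(v)}{p-1}\big)$-controlled.
\end{prop}
\begin{proof}
We can assume $p<\infty$. Put $n=p-1$. By (\ref{e-monotone}), it is enough to prove
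\begin{equation}\label{e-demailly}
\theta(v,u)\le\tau(v,u)+\frac{j\dist(v,u)+A^\times(v)}n
\end{equation}
for divisorial $v,u$ on $K_j$. Multiplying the $x_i$ by a power of $\pi$ changes none of these terms, so we can assume $v(x_i),u(x_i)\ge0$. Fix $f\in R[x]$ of degree $e\ge1$, and fix $\lambda\in\Z[1/p]$ with $0<\lambda e\le n$.

\emph{Step 1.}
We claim that there are a finite extension $K'/K$, a power $q$ of $p$, and an element $h\in K'[x_1^{1/q},\dots,x_j^{1/q}]$ of degree at most $\lambda e$, such that
\begin{equation}\label{e-root}
\tilde v(h)=\lambda v(f)\qquad\text{and}\qquad\tilde u(h)=\lambda u(f)
\end{equation}
for all extensions $\tilde v$ of $v$ and $\tilde u$ of $u$.

If $K$ has characteristic $p$, take $h=f^\lambda$. Otherwise apply \ref{ss-perfectoid} to the homogenisation of $f$, with $\varepsilon<1$ and $c$ large. Every extension of $v$ or $u$ to $\overline K(x^{1/p^\infty})$ defines a point of $\operatorname{Spa}(S,S^\circ)$ with $X_0=1$, and $|g^\sharp|=|f|$ at all these points. Since $S^\flat$ is perfect, $g^\lambda$ is defined. The element $(g^\lambda)^\sharp$ is homogeneous of degree $\lambda e$, being a limit of $p$-power powers of homogeneous lifts, and it has the values (\ref{e-root}). Set $X_0=1$, and let $h$ be a finite sum of monomials with coefficients in $\overline K$ which is sufficiently close to it in the Gauss norm.

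\emph{Step 2.}
Choose an orthogonal basis $\zeta_\beta$ of $K'$ over $K$, with dual basis $\phi_\beta$. Write
$$
h=\sum_{\beta,a}\zeta_\beta x^af_{\beta,a},\qquad a\in\big([0,1)\cap\tfrac1q\Z\big)^j,
$$
where the $f_{\beta,a}\in K[x]$ have degree at most $n$. We claim that
\begin{equation}\label{e-coefficient}
v(\zeta_\beta x^af_{\beta,a})\ge\lambda v(f)-A^\times(v).
\end{equation}
The left hand side does not depend on the choice of an extension of $v$.

Let $\phi\colon K'(x^{1/q})\to K_j$ be the functional which takes the coefficient of $\zeta_\beta x^a$. Let $\omega$ and $\omega'$ be the wedge products of the forms $d\log x_i$ and $d\log x_i^{1/q}$ respectively. In every characteristic, the trace map on canonical forms from $K'(x^{1/q})$ to $K'(x)$ sends $x^c\omega'$ to $x^c\omega$ if $c\in\Z^j$, and to zero otherwise. Hence
$$
\phi\otimes\omega=x^{-a}\,\phi_\beta\otimes\omega',
$$
where $\phi_\beta$ is viewed as an element of $\omega_{K'/K}$. By Lemma \ref{l-duality}(2), the weight of $\phi_\beta$ at the valuation of $K'$ is $-v(\zeta_\beta)$. Applying Lemma \ref{l-disc} to the variables $x_i^{1/q}$ in turn, we get
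$$
A_{\phi\otimes\omega}(\tilde v)\ge-v(\zeta_\beta x^a)
$$
for every extension $\tilde v$. Now (\ref{e-coefficient}) follows from Lemma \ref{l-duality}(2) and (\ref{e-root}).

\emph{Step 3.}
Since $\deg f_{\beta,a}\le n<p$ and $0\le a_i<1$, we have
\begin{align*}
\lambda u(f)&\ge\min_{\beta,a}u(\zeta_\beta x^af_{\beta,a})\\
&\ge\min_{\beta,a}v(\zeta_\beta x^af_{\beta,a})-j\dist(v,u)-n\tau(v,u)\\
&\ge\lambda v(f)-A^\times(v)-j\dist(v,u)-n\tau(v,u).
\end{align*}
Letting $\lambda$ tend to $n/e$ gives (\ref{e-demailly}).
\end{proof}

\section{\bf Approximation by valuations of bounded complexity}

In this section we prove Theorem \ref{t-approx}, starting with controlled valuations.

\begin{prop}\label{p-tower}
Let $d\ge0$ and $b\ge1$. Then there exist $N,C,\kappa>0$, depending only on $d,b$, with the following property. If $v$ is a $(\kappa,\sigma)$-controlled valuation on $K_d$ with $\sigma>0$, then there is a divisorial valuation $w$ of complexity at most $N$ such that
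$$
A(w)+b\dist(v,w)\le A(v)+C\sigma.
$$
\end{prop}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. We take $\kappa\le1/(2b)$. Put $v'=v_{d-1}$ and $y=x_d$, and write $v$ as the restriction of $v'_{z,r}$.

\emph{Step 1.}
Call a rational number $\rho\le r$ \emph{admissible} if the disc of centre $z$ and depth $\rho$ contains at least $(\deg g)/(2b)$ roots of some polynomial $g$ with $1\le\deg g<p$. Taking $g=y$ shows that admissible numbers exist. Let $r_0$ be their supremum, and choose an admissible $\rho\ge r_0-\sigma$, together with its polynomial $g$.

Let $v^*$ be the restriction of $v'_{z,\rho}$, and put $\ell=r-\rho$. By (\ref{e-roots}) and the definition of $r_0$,
$$
\dist(v,v^*)=\theta(v,v^*)\le\ell\qquad\text{and}\qquad\tau(v,v^*)\le\sigma+\frac\ell{2b}.
$$
Since $v$ is $(\kappa,\sigma)$-controlled, it follows that
\begin{equation}\label{e-enlarge}
b\dist(v,v^*)\le\ell+2b\sigma.
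\end{equation}

\emph{Step 2.}
Let $C_1$ be the constant of Lemma \ref{l-lift} for $2b$. Apply induction to $v'$, with $bC_1$ in place of $b$, after decreasing $\kappa$ if necessary. We get $w'$ of bounded complexity on $K_{d-1}$ and a constant $C'$ such that
\begin{equation}\label{e-induction}
A(w')+bC_1\dist(v',w')\le A(v')+C'\sigma.
\end{equation}
Lemma \ref{l-lift}, applied to $v^*$, gives an extension $w$ of $w'$ with $\dist(v^*,w)\le C_1\dist(v',w')$. Its disc has depth at most $\rho$ and contains at least $(\deg g)/(4b)$ roots of $g$. Since $\deg g<p$, Lemma \ref{l-complexity} bounds the complexity of $w$, and Lemma \ref{l-disc} gives $A(w)\le A(w')+\rho$. Using (\ref{e-enlarge}), (\ref{e-induction}) and Lemma \ref{l-disc} again, we obtain
\begin{align*}
A(w)+b\dist(v,w)&\le A(w')+\rho+\ell+2b\sigma+bC_1\dist(v',w')\\
&\le A(v')+r+(C'+2b)\sigma\\
&\le A(v)+(C'+2b)\sigma.\qedhere
\end{align*}
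\end{proof}

Propositions \ref{p-demailly} and \ref{p-tower} together prove Theorem \ref{t-approx} up to an error proportional to $A^\times(v)/p$. This error is unbounded. We remove it by changing coordinates repeatedly, and we use Proposition \ref{p-fujita} to stop the complexity from growing.

\begin{proof}[Proof of Theorem \ref{t-approx}]
\emph{Step 1.}
Let $N$ be given by Proposition \ref{p-tower} for $d$ and $2b$. Let $\mathcal C$ be the set of divisorial valuations on $K_d$ of complexity at most $N$. Suppose that the conclusion fails for some $v$ and $\sigma>0$, so that
\begin{equation}\label{e-fail}
A(w)+b\dist(v,w)>A(v)+\sigma\qquad\text{for all }w\in\mathcal C.
\end{equation}
We will show that if $p$ is large in terms of $d,b$, then for every $w\in\mathcal C$ there is $w^+\in\mathcal C$ with
\begin{equation}\label{e-improve}
A(w^+)+2b\dist(v,w^+)\le A(v)+\dist(v,w)+\frac\sigma2.
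\end{equation}
Comparing this with (\ref{e-fail}) for $w^+$ gives $\dist(v,w^+)<\dist(v,w)-\sigma/2$. Starting from the Gauss valuation and iterating, we reach a negative distance, which is absurd.

\emph{Step 2.}
Fix $w\in\mathcal C$ and a monomial system $P_1,\dots,P_d$ for $w$ of degree at most $N$. Assume $p>N^d$. The Jacobian $J$ of $P$ is then non-zero, and it has degree at most $dN$. We denote restriction to $K(P)$ by a bar, and write $A_P$ and $A_P^\times$ for weights in the variables $P$. By Lemma \ref{l-duality}(1),
\begin{equation}\label{e-jacobian}
A_P(\bar u)=A(u)+u(J)
\end{equation}
for every divisorial $u$ on $K_d$. Since $\bar w$ is monomial, $A_P^\times(\bar w)=0$. So (\ref{e-jacobian}) and (\ref{e-fail}) give
\begin{equation}\label{e-size}
A^\times_P(\bar v)\le A(v)-A(w)+2dN\dist(v,w)\le(b+2dN)\dist(v,w).
\end{equation}

\emph{Step 3.}
Let $C_2$ be the constant of Lemma \ref{l-cover} for $d,N$, and put $b_1=C_2(2b+dN)$. Let $N_1,C_1,\kappa_1$ be given by Proposition \ref{p-tower} for $d,b_1$. All these numbers depend only on $d,b$. Assume that
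$$
p-1\ge d/\kappa_1\qquad\text{and}\qquad p-1\ge C_1(b+2dN).
$$
Apply Propositions \ref{p-demailly} and \ref{p-tower} to $\bar v$, in the variables $P$. By (\ref{e-size}), we get a divisorial valuation $\bar u$ on $K(P)$, of complexity at most $N_1$, with
$$
A_P(\bar u)+b_1\dist_P(\bar v,\bar u)\le A_P(\bar v)+\dist(v,w)+\frac\sigma4.
$$
By Lemma \ref{l-cover}, it has an extension $u$ to $K_d$ with $\dist(v,u)\le C_2\dist_P(\bar v,\bar u)$. Since $|u(J)-v(J)|\le dN\dist(v,u)$, equation (\ref{e-jacobian}) gives
\begin{equation}\label{e-u}
A(u)+2b\dist(v,u)\le A(v)+\dist(v,w)+\frac\sigma4.
\end{equation}

\emph{Step 4.}
A monomial system for $\bar u$ is also one for $u$, so $u$ has complexity at most $NN_1$. By Proposition \ref{p-fujita}, if $p$ is large in terms of $d,b$, then Proposition \ref{p-tower} for $d$ and $2b$ applies to $u$ with an arbitrarily small error. So there is $w^+\in\mathcal C$ with
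$$
A(w^+)+2b\dist(u,w^+)\le A(u)+\frac\sigma4.
$$
Together with (\ref{e-u}) and the triangle inequality, this proves (\ref{e-improve}).
\end{proof}

\section{\bf Singularities of fibrations}

In this section $R$ is an excellent discrete valuation ring, not necessarily complete.

\subsection{Divisors of small multiplicity}
The next proposition contains the geometric results in valuative form. The auxiliary variables in it are needed only for Corollary \ref{c-mult}, where they replace a Bertini theorem.

\begin{prop}\label{p-dirichlet}
Let $d,r\in\N$. Then there exist $p_0,C,c>0$, depending only on $d,r$, with the following property. Assume that $p>p_0$ and that
\begin{itemize}
\item $F$ is a normal projective variety over $K$ of dimension $d$ and degree at most $r$, with $H^0(\mathcal O_F)=K$,
\item $\omega$ is a non-zero rational canonical form on $F$,
\item $T$ is a finite set of variables of weight zero, $h_1,\dots,h_s\in K(F)(T)^*$, and $c_0,\dots,c_s\in\R$,
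\item $\sum_{i\ge1}c_i\Div(h_i)\ge\Div(\omega)$ on $F_{K(T)}$, and
\item the function
$$
a(v)=A_\omega(v)-\sum_{i\ge1}c_iv(h_i)+c_0
$$
on the divisorial valuations of $K(F)$ has a finite infimum $t$.
\end{itemize}
Then for every $Q\in\N$ there is a divisorial valuation $v$ with
$$
m(v)\le CQ^d\qquad\text{and}\qquad m(v)(a(v)-t)\le C/Q.
$$
In particular, if $m(v)a(v)\ge\epsilon$ for all $v$, where $\epsilon\in(0,1]$, then $t\ge c\,\epsilon^{d+1}$.
\end{prop}
\begin{proof}
\emph{Step 1.}
We reduce to complete $R$. By excellence, base change to $\widehat R$ preserves normality of models. It also preserves their special fibres and relative dualising sheaves. The base change of $F$ is normal and connected, hence integral. By Zariski's lemma (see \cite[Lemma 2.22]{K}), every divisorial valuation is reached by finitely many blowups with centres in the special fibres, and such blowups descend from $\widehat R$ to $R$. So the divisorial valuations over $R$ and over $\widehat R$ correspond, with the same values of $m$ and $a$.

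\emph{Step 2.}
Since $K$ is infinite, a general linear projection gives a finite morphism $F\to\PP^d_K$ of degree at most $r$. Let $x_1,\dots,x_d$ be affine coordinates, and let $H$ be the pullback of the hyperplane at infinity. Take $p_0\ge r$, so that the projection is separable. After adding one function to the $h_i$, we can assume $\omega=dx_1\wedge\dots\wedge dx_d$. The ramification divisor is effective, so
\begin{equation}\label{e-effective}
\sum c_i\Div(h_i)+(d+1)H\ge0.
\end{equation}

For $u$ divisorial on $K_d$, let $\psi(u)$ be the maximum of $\sum c_iv(h_i)$ over the extensions $v$ of $u$ to $K(F)$. Put
$$
\Phi(u)=A(u)-\psi(u)+c_0.
$$
By Lemma \ref{l-duality}(1), $\Phi(u)$ is the least value of $a$ at an extension of $u$. Thus $\inf\Phi=t$.

\emph{Step 3.}
Put $b=2r(d+1)$. We claim that
\begin{equation}\label{e-lipschitz}
|\psi(u)-\psi(u')|\le b\dist(u,u').
\end{equation}
The vectors $(c_1,\dots,c_s)$ satisfying (\ref{e-effective}) form a rational polyhedron, and $\psi(u)$ is continuous in this vector. So to prove the claim we can assume that the $c_i$ are rational. Take $k\in\N$ with all $kc_i\in\Z$, and put $h=\prod h_i^{kc_i}$. By (\ref{e-effective}), $h$ is a section of $k(d+1)H$. So its characteristic polynomial over $K_d(T)$ has coefficients in $K(T)[x]$ of degree at most $rk(d+1)$. The largest value of a root of this polynomial is $k\psi(u)$. After clearing denominators in $T$, the claim follows from \ref{ss-newton}.

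\emph{Step 4.}
Put $\sigma=Q^{-d-1}$, and choose $u_0$ with $\Phi(u_0)\le t+\sigma$. Enlarge $p_0$ so that Theorem \ref{t-approx} applies for $d,b$, and so that $p_0\ge N^d$, where $N$ is given by that theorem. By the theorem and (\ref{e-lipschitz}), there is $w$ of complexity at most $N$ with $\Phi(w)\le t+2\sigma$. Let $P_1,\dots,P_d$ be a monomial system for $w$ of degree at most $N$.

By Dirichlet's theorem, there are integers $1\le q\le Q^d$ and $n_1,\dots,n_d$ with
$$
\Big|w(P_i)-\frac{n_i}q\Big|\le\frac1{qQ}\qquad\text{for all }i.
$$
Let $\bar u$ be the monomial valuation on $K(P)$ with weights $n_i/q$. Then
$$
\dist_P(\bar w,\bar u)\le\frac1{qQ}\qquad\text{and}\qquad|A_P(\bar w)-A_P(\bar u)|\le\frac d{qQ}.
$$
Lift $\bar u$ to a valuation $u$ on $K_d$ by Lemma \ref{l-cover}. By (\ref{e-jacobian}) and (\ref{e-lipschitz}),
$$
\Phi(u)\le t+2\sigma+\frac{C'}{qQ},
$$
where $C'$ depends only on $d,r$. Let $v$ be an extension of $u$ to $K(F)$ with $a(v)=\Phi(u)$. Since $[K(F):K(P)]\le rN^d$, we have $m(v)\le rN^dq$. So the first assertion holds with $C=rN^d(2+C')$.

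For the second assertion, take $Q=\lceil2C/\epsilon\rceil\le3C/\epsilon$. Then $t\ge0$ and
$$
\epsilon\le m(v)a(v)\le CQ^dt+\frac\epsilon2,
$$
so $t\ge\epsilon^{d+1}/(2C(3C)^d)$.
\end{proof}

\subsection{Proofs of the main results}\label{ss-proofs}
Let $f\colon X\to Z$ be a contraction with $K_X+B\sim_\R0/Z$. Let $P$ be a prime divisor over $Z$, and let $R$ be its valuation ring. The divisorial valuations of the function field of $X$ over $R$ are the valuations $v=\ord_E/m_E$ with $E$ as in \ref{ss-pairs}, and $m(v)=m_E$.

Represent $K_X$ by $\omega\otimes\omega_Z$, where $\omega$ is a relative canonical form and $\omega_Z$ is a canonical form on $Z$. Write $K_X+B=f^*L+\sum c_i\Div(h_i)$, where $L$ is $\R$-Cartier. Then
\begin{equation}\label{e-discrepancy}
\frac{a(E,X,B)}{m_E}=A_\omega(v)-\sum c_iv(h_i)+c_0,
\end{equation}
where $c_0=1+\ord_P(\omega_Z)-\ord_P(L)$. On the generic fibre, $\sum c_i\Div(h_i)-\Div(\omega)$ is the restriction of $B$, so it is effective.

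\begin{proof}[Proof of Theorem \ref{t-bounded}]
Apply Proposition \ref{p-dirichlet} to the generic fibre and the function (\ref{e-discrepancy}), with $T$ empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $K$ be the function field of $Z$. It has characteristic zero, and the generic fibre $X_K$ is of Fano type. Let $F$ be the ample model of $-K_{X_K}$. The map $X_K\dashrightarrow F$ is a birational contraction defined over $K$. Let $B_F$ be the pushforward of $B$. Since $K_X+B\sim_\R0/Z$, the pair $(F,B_F)$ is crepant to the generic fibre of $(X,B)$. So $F_{\overline K}$ is an $\epsilon$-lc Fano variety.

By \cite[Theorem 1.1]{B21}, the $\epsilon$-lc Fano varieties of dimension $d$ form a bounded family in characteristic zero. Hence there are $n,r$, depending only on $d,\epsilon$, such that $-nK_F$ is very ample of degree at most $r$. This can be checked over $\overline K$. On $F$ we have
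$$
\sum c_i\Div(h_i)-\Div(\omega)=B_F\ge0.
$$
So Proposition \ref{p-dirichlet} applies to $F$ and the function (\ref{e-discrepancy}), and it gives $t_P\ge c\,\epsilon^{d+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-mult}]
As above, the generic fibre $F$ has degree bounded in terms of $d,\epsilon$. Write $K_X=\Div(\omega)$. Choose $k$ such that $-kK_X$ is Cartier and is generated by sections $g_1,\dots,g_n$, which we view as rational functions. Put $h=\sum T_ig_i$. Then $\frac1k\Div(h)\ge\Div(\omega)$ on $F_{K(T)}$. Since $v(h)=\min v(g_i)$, we have
$$
\frac{a(E,X,0)}{m_E}=A_\omega(v)-\frac1kv(h)+1
$$
for every divisorial valuation $v=\ord_E/m_E$. By Proposition \ref{p-dirichlet}, the left hand side is at least $c\,\epsilon^{d+1}$. If $E$ is a component of the special fibre, then $a(E,X,0)=1$, so $m_E\le1/(c\,\epsilon^{d+1})$.
\end{proof}

\subsection{The exponent is optimal}\label{ss-example}
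Let $k\ge2$ be an integer such that $2k$ is invertible in $R$. Let $v_0$ be the monomial valuation with $v_0(x_i)=k^{-i}$ for $1\le i\le d$. Let $X$ be the projective toric $R$-scheme with generic fibre $(\PP^1)^d$ whose special fibre has the divisor $E_0$ of $v_0$ as its only component. This component has multiplicity $k^d$.

Put $y_i=x_i^{k^i}/\pi$, and let $D_i$ be the closure of the divisor $y_i^2=1$ on the generic fibre. Put
$$
B=\Big(1-\frac1k\Big)E_0+\sum_{i=1}^dk^{-i}D_i,\qquad h_i=\frac{y_i^2-1}{y_i}.
$$
Then $K_X+B\sim_\Q0$, and (\ref{e-discrepancy}) becomes
$$
\frac{a(E,X,B)}{m_E}=A^\times(v)-\sum k^{-i}v(h_i)+k^{-d-1}.
$$

Put $s_i=v(x_i)-k^{-i}$. If $s_i\ne0$, then $-k^{-i}v(h_i)=|s_i|$. If $s_i=0$, then $v(h_i)\ge0$, and the disc of $v_i$ has depth at least $v(x_i)+v(h_i)$, because any two roots of $y_i^2=1$ differ by an element of value exactly $k^{-i}$. So Lemma \ref{l-disc} gives
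$$
a(E,X,B)\ge m_Ek^{-d-1}+\sum m_E|s_i|.
$$
If $k^d$ divides $m_E$, the first term is at least $1/k$. Otherwise, let $i$ be least such that $k^i$ does not divide $m_E$. Since $m_Ev(x_i)\in\Z$, we have $m_E|s_i|\ge1/k$.

On the generic fibre, $B$ has simple normal crossings and coefficients at most $1/2$. Thus $(X,B)$ is $\epsilon$-lc with $\epsilon=1/k$. On the other hand, $E_0$ computes $t_P=k^{-d-1}=\epsilon^{d+1}$.

\begin{thebibliography}{99}

\bibitem{AB} V.~Alexeev and A.~Borisov, \emph{On the log discrepancies in toric Mori contractions}, Proc. Amer. Math. Soc. 142 (2014), 3687--3694.

\bibitem{B16} C.~Birkar, \emph{Singularities on the base of a Fano type fibration}, J. Reine Angew. Math. 715 (2016), 125--142.

\bibitem{B19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019), 345--463.

\bibitem{B21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

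\bibitem{B23} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem{B25} C.~Birkar, \emph{Toroidal and toric models of fibrations over curves}, arXiv preprint (2025).

\bibitem{BC} C.~Birkar and Y.~Chen, \emph{Singularities on toric fibrations}, Sb. Math. 212 (2021), 288--304.

\bibitem{BMS} M.~Blickle, M.~Musta\c t\u a and K.~E.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. 57 (2008), 43--61.

\bibitem{ELS} L.~Ein, R.~Lazarsfeld and K.~E.~Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. 125 (2003), 409--440.

\bibitem{HJL} J.~Han, C.~Jiang and Y.~Luo, \emph{Shokurov's conjecture on conic bundles with canonical singularities}, Forum Math. Sigma 10 (2022), e38.

\bibitem{J} X.~Jiang, \emph{Boundedness of Stein degrees in positive characteristics}, arXiv:2609.06002.

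\bibitem{Kh} A.~G.~Khovanskii, \emph{Newton polyhedron, Hilbert polynomial, and sums of finite sets}, Funct. Anal. Appl. 26 (1992), 276--281.

\bibitem{K} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics 200, Cambridge University Press, 2013.

\bibitem{LM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.

\bibitem{MS} L.~Ma and K.~Schwede, \emph{Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers}, Invent. Math. 214 (2018), 913--955.

\bibitem{MP} S.~Mori and Yu.~Prokhorov, \emph{Multiple fibers of del Pezzo fibrations}, Proc. Steklov Inst. Math. 264 (2009), 131--145.

\bibitem{MN} M.~Musta\c t\u a and J.~Nicaise, \emph{Weight functions on non-archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015), 365--404.

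\bibitem{S} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. 116 (2012), 245--313.

\end{thebibliography}

\end{document}
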